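\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eb}{\varepsilon_\beta}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}

\begin{document}

\title[SOS level lines at the corners]
{Brownian Fluctuations of Solid-On-Solid Level Lines at the Corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that near the corners of the box the level lines of the low temperature
$(2+1)$-dimensional Solid-On-Solid surface above a hard wall fluctuate on the scale $\sqrt L$.
They converge to independent Brownian bridges whose clock is the slope of the limit shape.
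We also bound the fluctuations throughout the crossover to the flat sides.
\end{abstract}
\maketitle

\section{Level lines near the corners.}

\subsection{Introduction}
A low temperature Solid-On-Solid (SOS) surface which is forced to be non-negative in a box
of side $L$ rises to a plateau, surrounded by order $\log L$ nested level lines. On the macroscopic
scale each of the top lines follows the sides of the box and cuts off the four corners
along Wulff arcs \cite{CLMST}. The fluctuations around these arcs are conjectured to be
Brownian; see the discussion in \cite{DLZ}. In this paper we prove that conjecture.

The difficulty sits at the two ends of an arc. There the line arrives tangentially at the
side of the box, and it lands on a stack of unboundedly many lower lines, with which it
interacts in a way that is hard to control. We get around this with the idea used by
Caputo, Ioffe and Wachtel \cite{CIW} to confine a stack of Brownian polymers. By
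stochastic domination and scaling, everything under a given line is replaced by a
deterministic floor. The line is measured by how far a curved profile has to be lifted to
cover it, and this curved maximum obeys a contracting recursion. Each step involves a
single line, whose profile is straightened by a change of measure.

\subsection{Level lines of the SOS surface above a hard wall.}
Let $\Lambda_L=\{1,\dots,L\}^2$. The measure $\mu_L$ gives a function
$\phi:\mathbb Z^2\to\mathbb Z_{\ge0}$ which vanishes outside $\Lambda_L$ a probability proportional to
\[
\exp\Big(-\beta\sum_{x\sim x'}|\phi(x)-\phi(x')|\Big).
\]
Throughout, $\beta$ is large and fixed, and $\eb$ stands for any quantity which tends to zero as
$\beta\to\infty$, uniformly in the other parameters. Constants $c,C$ may depend on $\beta$ unless they are called absolute.
``With high probability'' (w.h.p.) means with probability tending to one as $L\to\infty$.

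An $h$-contour is a closed dual circuit with $\phi\ge h$ along its inner side and
$\phi\le h-1$ along its outer side. Let $\tau$ be the step free energy of the model without a
wall, regarded as a norm on $\mathbb R^2$, and let
$\mathcal W=\{t: t\cdot x\le\tau(x)\ \forall x\}$ be its Wulff body. Set
\[
H(L)=\Big\lfloor\frac{\log L}{4\beta}\Big\rfloor,\qquad
\lambda(L)=c_\infty(1-e^{-4\beta})\,Le^{-4\beta H(L)} .
\]
The constant $c_\infty$ and the critical value $\lambda_c$ below are those of \cite{CLMST}. We
need only the leading low temperature asymptotics
\begin{equation}\label{eq:consts}
c_\infty=1+\eb,\quad \lambda_c=(4+\eb)\beta,\quad \tau(1,0)=\beta+\eb,\quad
\tau(1,1)=2\beta-2\log2+\eb .
\end{equation}
We always let $L\to\infty$ along a sequence on which $\lambda(L)\to\lambda\ne\lambda_c$.
For fixed $k$, call the level $h=H(L)-k$ \emph{visible} if $k\ge1$, or if $k=0$ and $\lambda>\lambda_c$.

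\begin{thmA}[Caputo, Lubetzky, Martinelli, Sly, Toninelli {\cite[Theorems 1--3]{CLMST}}]
The following hold w.h.p.
\begin{itemize}
\item[(i)] At a visible level $h=H(L)-k$ there is exactly one $h$-contour $\gamma_h$ of length at least
$(\log L)^2$. There is no such contour above the highest visible level. After rescaling by $1/L$,
the contour $\gamma_h$ and the region it encloses converge in Hausdorff distance to $\partial\mathcal K$ and
$\mathcal K$, where $\mathcal K$ is the union of all translates of
$(\lambda e^{4\beta k})^{-1}\mathcal W$ inside the unit square.
\item[(ii)] Fix $\varepsilon>0$. Along any compact part of the interior of a flat side of
$\mathcal K$, the contour of the highest visible level stays within distance $L^{1/3+\varepsilon}$ of
that side of the box.
\end{itemize}
\end{thmA}

\subsection{Flat sides and curved corners.}
Most later work concerns the flat sides, where the relevant scale is $L^{1/3}$. The candidate limit
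was introduced in \cite{CIW}, and it was derived for random walks in \cite{HKS}. For the surface itself see
\cite{CKL} and the recent preprint \cite{SOS123}. The Discrete Gaussian model is treated in \cite{CL1,CL2}.

On curved portions, the classical result is the central limit theorem of Dobrushin and Hryniv
\cite{DH} for one Ising interface with fixed endpoints and a prescribed area. The work closest
to ours is that of Dembo, Lubetzky and Zeitouni \cite{DLZ}. They study a
$(1+1)$-dimensional SOS curve with an area tilt in a wedge, as a model for the corner of a level line, and they point to
the passage from the flat to the curved portion as a particular difficulty. For the $(2+1)$-dimensional surface we know of no
earlier limit theorem for the fluctuations at the corners.

\subsection{The results.}

\subsubsection{\bf Notation.}
Given a corner of the box, rotate it to the south-east position and put the origin at the
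dual vertex in that corner. We use the coordinates
\[
s=x_1+x_2,\qquad y=x_2-x_1 .
\]
Near the corner the box is the wedge $\{y>|s|\}$. Dual steps have increments $(\Delta s,\Delta y)\in\{\pm1\}^2$.
The east step $(1,-1)$ and the north step $(1,1)$ are called \emph{forward}, and the other two
\emph{backward}. We write $\bar s$ for the $s$-coordinate of the midpoint of a step. Roundings to lattice points are suppressed.
For integer $s$, let $Y_h(s)$ be the least $y$ with $(s,y)\in\gamma_h$, and interpolate linearly.

\subsubsection{\bf Main results.}
In Section~\ref{sec:single} we construct numbers $r_h=(1+\eb)e^{4\beta h}$, a number $t_*=\beta+O(1)$ and an even analytic
function $\fm$ on $[-1.2\beta,1.2\beta]$, none of them depending on $L$, such that
\begin{equation}\label{eq:m}
\fm''>0,\qquad \fm(t_*)=t_*,\qquad \fm'(t_*)=1,\qquad \fm(t)=2\log\big(2\cosh(t/2)\big)+\eb .
\end{equation}
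Thus the graph of $\fm$ is tangent to the wedge at $\pm t_*$. For a visible level, $r_h$ is of order $L$.

\begin{theorem}\label{thm:main}
Let $\beta$ be large, let $h$ be a visible level and write $r=r_h$. Then, weakly in $C[-t_*,t_*]$,
\begin{equation}\label{eq:main}
\frac{Y_h(rt)-r\,\fm(t)}{\sqrt r}\ \Longrightarrow\ 2\,\mathfrak B\Big(\frac{1+\fm'(t)}2\Big),
\end{equation}
where $\mathfrak B$ is a standard Brownian bridge on $[0,1]$. The convergence holds jointly over
the four corners and any finite number of visible levels, and the limiting bridges are independent.
\end{theorem}

The limiting covariance is therefore $(1+\fm'(t))(1-\fm'(t'))$ for $t\le t'$. Our second result
covers the approach to the tangency points $\pm s_*$, where $s_*=t_*r$.

\begin{theorem}\label{thm:env}
In the same setting, fix $\varepsilon>0$. W.h.p.\ every vertex $(s,y)$ of $\gamma_h$ with
$|s|\le s_*$ and $y\le1.2\beta r$ satisfies
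\[
\big|y-r\,\fm(s/r)\big|\le L^{\varepsilon}\big(L^{1/3}+\sqrt{s_*-|s|}\,\big).
\]
\end{theorem}

\begin{remark}
The number $1/r_h$ is the free energy difference between plateaux at heights $h$ and $h-1$.
By comparison with Theorem~A, the graph of $\fm$ is a dilate of the Wulff arc. The proof shows that
\eqref{eq:main} is unchanged if $Y_h(s)$ is replaced by any other crossing with $y\le1.2\beta r$. We do not treat
$\lambda=\lambda_c$, and we do not identify a scaling limit in the window $|s|=s_*+O(L^{2/3})$.
\end{remark}

\subsection{Structure of the proof.}
From now on $h$ is visible, $r=r_h$ and $\ell=(\log L)^2$. The proof has three ingredients.

\subsubsection{\bf A single line in a slab.}
Let $0.9\beta r\le a\le1.1\beta r$. Denote by $\nu_{a,y_0}$ the SOS measure, with the constraint $\phi\ge0$, on the slab
$\{|s|<a\}$, with boundary heights $h$ for $y>y_0$ and $h-1$ for $y\le y_0$. There is then a dual
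path $\gamma$ from $(-a,y_0)$ to $(a,y_0)$ which has $\phi\ge h$ on its left and $\phi\le h-1$ on its
right. We make it unique by turning left whenever there is a choice. Call $h$ and $h-1$ the
\emph{plateau values} on the two sides of $\gamma$. Put
\[
g(s)=y_0+\sum_{\text{steps with }\bar s<s}\Delta y,\qquad
\widehat g(s)=g(s)-y_0-r\big[\fm(s/r)-\fm(a/r)\big].
\]

\begin{proposition}\label{prop:single}
{\rm(a)} With $\nu_{a,y_0}$-probability $1-O(L^{-10})$ the following hold.
\begin{itemize}
\item $|\widehat g(s)|\le\ell\sqrt{a-|s|}+Cr^{0.3}$ for all $s$.
\item $|g(s+1)-g(s)|\le\ell$ for all $s$, and $|y-g(s)|\le\ell$ for all vertices $(s,y)$ of $\gamma$.
\item On either side of $\gamma$, and within distance $L^2$ of it, the sites where $\phi$ differs from
the plateau value form $*$-connected components of diameter less than $\ell$.
\end{itemize}
{\rm(b)} If $a\ge s_*$ and $a/r\to t_*$, then $r^{-1/2}\widehat g(rt)$ converges weakly in $C[-t_*,t_*]$ to the
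right-hand side of \eqref{eq:main}.
\end{proposition}

\subsubsection{\bf Stochastic domination.}
Let $B(x,\rho)$ be the sup-norm ball. Write $\phi\succeq j$ at $x$ if $B(x,10\ell)$ contains no
nearest neighbour path of diameter at least $\ell$ on which $\phi<j$. Define $\phi\preceq j$ at $x$
in the same way, using paths on which $\phi>j$. On the event of Proposition~\ref{prop:single}(a), at sites of the slab within distance $L^2/2$ of $\gamma$,
\begin{equation}\label{eq:reflevels}
h-1\preceq\phi\preceq h,\qquad \phi\succeq h\ \text{ if }y\ge g(s)+\ell^3,\qquad
\phi\preceq h-1\ \text{ if }y\le g(s)-\ell^3 .
\end{equation}
For the first assertion note that a path with $\phi>h$, or one with $\phi<h-1$, cannot cross $\gamma$.

For a set of sites $V$, let $\partial V$ be its outer boundary, and let $V^\circ$ consist of the sites at
distance more than $2\ell$ from $V^c$.

\begin{lemma}\label{lem:SD}
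Let $|V|\le L^3$. Let $\phi^\hi,\phi^\lo\ge0$ be random fields which, within distance $20\ell$ of $V$, have the
conditional laws of the SOS model above the wall, except that $\phi^\lo$ may be frozen at zero
outside $\Lambda_L$. Choose $j(x)\in\{h-1,h\}$ for each $x\in\partial V$ at which $\phi^\lo$ is not frozen.
Let $\mathcal G$ be the event that $\phi^\hi\succeq j(x)$ and $\phi^\lo\preceq j(x)$ at all these $x$.
Then there is a coupling with
\[
\mathbb P\big(\mathcal G\text{ holds, but }\phi^\lo\le\phi^\hi\text{ fails somewhere on }V^\circ\big)=O(L^{-10}).
\]
The same holds simultaneously for a bounded number of regions at mutual distance at least $50\ell$, each with its own visible level.
\end{lemma}

The proof is in Appendix~\ref{app:SD}.

\subsubsection{\bf A recursion.}
Continue the arc $r\fm(s/r)$ for a length $\sigma$ beyond its tangency points. Its ends then lie at distance of order
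$\sigma^2/r$ from the sides of the box. If $\gamma_h$ is already known to be closer to the sides than that,
it is dominated by a single line with these endpoints. After a lift by slightly more than $\sqrt\sigma$,
the single line never sees the sides or the lower stack. So a bound $\sigma^2/r$ improves to
roughly $\sqrt\sigma$, which permits a smaller $\sigma$. The fixed point is $\sigma=r^{2/3}$. There the lift is
$o(\sqrt r)$, and $\gamma_h$ is trapped between two single lines with the same limit. This is carried out in
Section~\ref{sec:rec}.

\section{The single line.}\label{sec:single}
In this section we prove Proposition~\ref{prop:single}. We allow the right endpoint to be any $(a,y_1)$,
with the boundary heights on that side switching at $y_1$. Below, $X$ ranges over finite connected sets of sites, and $X$
\emph{touches} $\gamma$ if one of its sites is incident to a vertex of $\gamma$. The following representation is proved in
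Appendix~\ref{app:law}.

\begin{lemma}\label{lem:law}
There are $r=r_h=(1+\eb)e^{4\beta h}$ and an absolute constant $\kappa>0$ such that, for given endpoints, the probability of
$\gamma$ is proportional to
\begin{equation}\label{eq:law}
\exp\Big(-\beta|\gamma|+\sum_{\rm steps}\frac{\bar s}{2r}\,\Delta y+\sum_{X\text{ touching }\gamma}\Psi(X,\gamma)\Big),
\qquad|\Psi(X,\gamma)|\le e^{-\kappa\beta|X|}.
\end{equation}
The term $\Psi(X,\gamma)$ depends, in a translation covariant way, only on $X$, on the oriented edges of $\gamma$ within
distance $3$ of $X$, and on the boundary conditions on those sides of the slab which $X$ meets.

For $X$ inside the slab, $\Psi$ equals a function $\Psi_h$ which does not depend on the slab, and which is invariant under the
reflection $s\mapsto-s$ combined with reversal of $\gamma$. There is a function $\Psi_\infty$ with the same
properties, independent of $h$, such that $|\Psi_h-\Psi_\infty|\le Cr^{-0.7}e^{-\kappa\beta|X|}$.
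\end{lemma}

\subsection{Decomposition into pieces}
We use the renewal method of Ornstein--Zernike theory, see \cite{CIV,IST}. In diagonal coordinates a direct count
gives all that we need.

Add to $\Psi(X,\gamma)$ the quantity $e^{-\kappa\beta|X|}$ times the number of edges of $\gamma$ with an
endpoint incident to $X$. This makes each term non-negative. The total added is a constant multiple of $|\gamma|$,
so it is compensated by changing $\beta$ to some $\beta'=\beta+\eb$ which does not depend on $h$. Apart from the tilt, the weight is then
\[
e^{-\beta'|\gamma|}\prod_X\big(1+\psi(X,\gamma)\big),\qquad0\le\psi\le e^{-\kappa\beta|X|/2}.
\]
Expanding the product gives non-negative weights on pairs $(\gamma,\mathcal X)$, where $\mathcal X$ is a finite family
of sets touching $\gamma$.

An integer $s\in(-a,a)$ is a \emph{break} if $\gamma$ visits the diagonal with coordinate $s$ exactly once, and no site
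of any $X\in\mathcal X$ has its $s$-coordinate within $10$ of $s$. Cutting at the breaks gives a first piece, some middle pieces and a
last piece. Pieces can be concatenated freely and their weights multiply. Middle pieces involve only $\Psi_h$.

For a piece $\omega$, let $(T,Y)$ be its displacement, and let $|\omega|$ be its number of steps plus $\sum|X|$. A piece is
\emph{trivial} if it is one forward step with no sets attached. Put
\[
\alpha_0(\theta)=\beta'-\log(2\cosh\theta),\qquad
\mathbb D=\{\theta\in\mathbb C:|\mathrm{Re}\,\theta|\le0.6\beta,\ |\mathrm{Im}\,\theta|\le0.1\}.
\]

\begin{lemma}\label{lem:pieces}
Give each step the weight $e^{-\beta'+\alpha\Delta s+\theta\Delta y}$, where $\theta\in\mathbb D$ and
$|\alpha-\alpha_0(\theta)|\le1$, and where $\alpha,\theta$ may depend on $\bar s$. Give each set the weight $e^{-\kappa\beta|X|/2}$.
Then
\[
\sum_{\omega}|\mathrm{weight}(\omega)|\,e^{|\omega|}\le\eb,
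\]
the sum being over non-trivial pieces of any kind starting at a given vertex. If the steps in one direction have
weights of modulus at most $p$, then the pieces containing such a step contribute at most $Cp$, with $C$ absolute.
\end{lemma}

\begin{proof}
The moduli of the two forward weights add up to at most $3$, and each backward weight has modulus at most
$e^{-0.7\beta}$. Let $b$ be the number of backward steps and $m=\sum|X|$, so that $b+m\ge1$. A diagonal which is not a
break either contains an endpoint of a backward step, or is close to some $X$. Hence $|\omega|\le C(b+m)$ with $C$ absolute. A piece with $n$ steps therefore satisfies
\[
e^{|\omega|}\le e^{-\kappa'\beta}\,e^{-5n}\,e^{(6C+\kappa'\beta)(b+m)}\qquad\text{for any }\kappa'\ge0 .
\]
Take $\kappa'>0$ small, and absorb the last factor into the backward steps and the sets. The four step weights then add up to at most
$4$, and the sum over $\mathcal X$ is at most $e^n$. The total is at most
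$e^{-\kappa'\beta}\sum_{n\ge1}(4e^{-4})^n$. For the last claim take $\kappa'=0$ and sum over the position of the marked step.
\end{proof}

\subsection{The limit shape}
Let $q_h(\omega)$ be the untilted weight of a middle piece. The equation
\begin{equation}\label{eq:alpha}
\sum_\omega q_h(\omega)\,e^{\alpha T+\theta Y}=1
\end{equation}
reads $e^{\alpha-\alpha_0(\theta)}+\eb=1$, with an analytic error term. By Rouch\'e's theorem it has a unique solution
$\alpha_h(\theta)=\alpha_0(\theta)+\eb$ with $|\alpha_h-\alpha_0|\le1$, and this solution is analytic on $\mathbb D$.
It is even by the reflection symmetry. Define $\alpha_\infty$ in the same way from $\Psi_\infty$.
By Lemmas~\ref{lem:law} and \ref{lem:pieces}, the two left-hand sides of \eqref{eq:alpha} differ by $O(r^{-0.7})$. Hence
\begin{equation}\label{eq:rate}
\alpha_h=\alpha_\infty+O(r^{-0.7}),
\end{equation}
and the same holds for derivatives on $\mathbb D'=\{|\mathrm{Re}\,\theta|\le0.58\beta,\ |\mathrm{Im}\,\theta|\le0.05\}$.

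For real $\theta$ the terms of \eqref{eq:alpha} form a probability distribution. Differentiation gives, for $h\le\infty$,
\[
-\alpha_h'=\frac{\mathbb EY}{\mathbb ET},\qquad-\alpha_h''=\frac{\mathbb E(Y+\alpha_h'T)^2}{\mathbb ET}>0 .
\]
The last inequality is strict because both trivial pieces have positive mass. Define
\[
\fm(t)=\text{const}-2\alpha_\infty(t/2).
\]
Then $\fm'(2\theta)-1=\mathbb E(Y-T)/\mathbb ET$, and $(Y-T)/2$ is the number of west steps minus the number of east steps.

Take $\theta=\beta/2+K$. Up to absolute constant factors, a north step has weight $1$, an east step has weight $e^{-\beta-2K}$, and a west step has weight
$e^{-\beta+2K}$. If $K$ is a large absolute constant, the piece north--north--west--north--north outweighs
the contribution of all east steps, by the last claim of Lemma~\ref{lem:pieces}. Then $\fm'(2\theta)>1$. If $-K$ is large, the
trivial east piece outweighs the contribution of all west steps, and $\fm'(2\theta)<1$. So $\fm'(t_*)=1$ for a unique
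$t_*=\beta+O(1)$. Choosing the constant so that $\fm(t_*)=t_*$ gives \eqref{eq:m}.

\subsection{Straightening of the arc}
As in \cite{DH}, the area term has been written as a tilt of the increments which depends on the position. It plays the part of
the Girsanov transform in \cite{CIW}. For a function $\Theta$ of $\bar s$, let $\widehat Z(\Theta)$ be the
total weight of the pairs $(\gamma,\mathcal X)$ with \emph{free} right endpoint, when each step has weight
$e^{-\beta'+\alpha_h(\Theta(\bar s))\Delta s+\Theta(\bar s)\Delta y}$. The factors containing $\alpha_h$ multiply to
$\exp\sum_{\bar s}\alpha_h(\Theta(\bar s))$, whatever the path.

\begin{lemma}\label{lem:Z}
If $\Theta$ takes values in $\mathbb D'$ and has total variation at most $2\beta$, then $|\widehat Z(\Theta)|\le C$.
If in addition $\Theta$ is real, then $\widehat Z(\Theta)\ge c$.
\end{lemma}

\begin{proof}
Fix $s_0$. Let $z(s)$ be the total weight of the strings of middle pieces from $s_0$ to $s$, with $z(s_0)=1$. Let
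$k_s(T)$ be the total weight of the single middle pieces from $s-T$ to $s$. Then
\[
z(s)=\sum_{T\le s-s_0}k_s(T)\,z(s-T),\qquad|k_s(T)|\le\eb e^{-T}\ \text{ for }T\ge2 .
\]
Put $K_s=\sum_{T\le s-s_0}k_s(T)$ and $e_s=|K_s-1|$. Compare with \eqref{eq:alpha} at the constant value $\Theta(s-\frac12)$. By Lemma~\ref{lem:pieces},
\[
e_s\le Ce^{-(s-s_0)}+C\sum_{T\le s-s_0}e^{-T/2}\operatorname*{osc}_{[s-T,s]}\Theta,\qquad\text{so}\qquad\sum_se_s\le C .
\]
The differences $d_s=z(s)-z(s-1)$ satisfy
\[
d_s=(K_s-1)z(s-1)-\sum_{2\le T\le s-s_0}k_s(T)\,(d_{s-1}+\dots+d_{s-T+1}).
\]
Summing moduli gives $\sum_{s\le t}|d_s|\le2\sum_{s\le t}e_s|z(s-1)|$, and Gronwall's inequality yields $|z|\le C$.
For real $\Theta$ we have $z(s)\ge K_s\min_{s_0\le s'<s}z(s')$ and $K_s\ge\frac12$, so $z\ge c$.

It remains to sum over the first and last pieces, and over pairs without breaks, using Lemma~\ref{lem:pieces}. For the lower bound
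keep only trivial first and last pieces.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:single}}
Let $\mathbf P$ be the probability measure on pairs with free right endpoint which corresponds to
$\Theta_0(\bar s)=\bar s/2r$. By \eqref{eq:law}, conditioning $\mathbf P$ on $g(a)=y_0$ gives the law of $\gamma$ under
$\nu_{a,y_0}$.

For a complex function $\zeta$, let $\|\zeta\|$ be its supremum norm plus its total variation. By
Lemma~\ref{lem:Z} and Cauchy's estimate, $\widehat Z(\Theta_0+\zeta)/\widehat Z(\Theta_0)=1+O(\|\zeta\|)$ for $\|\zeta\|\le0.01$. That is,
\begin{equation}\label{eq:mgf}
\mathbf E\exp\Big(\sum_{\rm steps}\zeta(\bar s)\Delta y\Big)
=\big(1+O(\|\zeta\|)\big)\exp\sum_{\bar s}\big[\alpha_h(\Theta_0)-\alpha_h(\Theta_0+\zeta)\big](\bar s).
\end{equation}
Denote the left-hand side by $F(\zeta)$. We claim that there is $\delta>0$ such that
\begin{equation}\label{eq:freq}
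|F(\zeta+ip)|\le Ce^{-cp^2r}F(\mathrm{Re}\,\zeta)
\end{equation}
for all real constants $|p|\le\pi/2$, provided that $\|\zeta\|\le\delta$ and $|\mathrm{Im}\,\zeta|=O(r^{-1/2})$.

For $|p|\le\delta$ this follows from \eqref{eq:mgf}, since $\alpha_h''\le-c$ on the real axis. For $\delta\le|p|\le\pi/2$, compare with the real
tilt $\Theta_0+\mathrm{Re}\,\zeta$. The modulus of the sum of the two trivial weights drops by a factor $1-c$, and the modulus of every other
weight is unchanged. So for small $\eta>0$ the moduli of the new kernels, multiplied by $e^{\eta T}$, still
add up to at most $1+e_s$. This gives $|z(s)|\le Ce^{-\eta(s-s_0)}$, and \eqref{eq:freq} follows.

Let $D_I$ be the increment of $g$ over an interval $I$ minus $\sum_{\bar s\in I}(-\alpha_h')(\Theta_0(\bar s))$. By
\eqref{eq:rate}, $\widehat g(s)=D_{[-a,s]}+O(r^{0.3})$. Since $\alpha_h$ is even, $D_{[-a,a]}=g(a)-y_0$, which is an even integer.
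Thus
\begin{equation}\label{eq:inv}
\mathbf E\Big[\exp\Big(\sum\zeta\Delta y\Big);\ g(a)=y_0\Big]=\frac1\pi\int_{-\pi/2}^{\pi/2}F(\zeta+ip)\,dp .
\end{equation}

First let $\zeta$ be $ir^{-1/2}$ times a fixed step function of $\bar s/r$, and rescale $p$ by $r^{-1/2}$. By
\eqref{eq:mgf}, \eqref{eq:freq} and dominated convergence, $\mathbf P(g(a)=y_0)\asymp r^{-1/2}$. Moreover, in the
setting of (b), the conditional finite dimensional laws of $r^{-1/2}D_{[-a,rt]}$ converge to those of a
centred Gaussian process with independent increments, pinned at $\pm t_*$. Its variance rate is $-\alpha_\infty''(t/2)=2\fm''(t)$.
Since $\fm'$ runs from $-1$ to $1$, this is the process in \eqref{eq:main}.

Next let $\zeta=x\mathbf 1_I$ with $x$ real and $|x|\le\delta/3$. Then \eqref{eq:mgf}--\eqref{eq:inv} give
\begin{equation}\label{eq:subG}
\mathbf E\big[e^{xD_I}\,\big|\,g(a)=y_0\big]\le Ce^{Cx^2|I|}.
\end{equation}
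So the conditional fourth moment of $D_I$ is at most $C|I|^2$. Tightness follows, and (b) is proved.

Applying \eqref{eq:subG} to the shorter of $[-a,s]$ and $[s,a]$ gives the first item of (a). By
Lemma~\ref{lem:pieces} and the bounds on $z$, the conditional probability of a piece with $|\omega|\ge\ell$ is at most
$Cr^{3/2}e^{-\ell}$. This gives the second item. The third follows from \eqref{eq:ext} in Appendix~\ref{app:law}.\qed

\section{The curved maximum and the proof of the theorems.}\label{sec:rec}
In this section $\phi$ has law $\mu_L$, and $\varepsilon>0$ is small and fixed.

\subsection{Replacing the lower stack by a floor}
By \eqref{eq:consts}, every visible level has $\beta r\le0.26L$. In particular the triangles $\{y\le1.4\beta r\}$ at the four corners
are far from each other.

\begin{lemma}\label{lem:crude}
Fix $\delta>0$. W.h.p.\ the following hold at all sites of the box with $y\le1.4\beta r$.
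\begin{itemize}
\item[(i)] $\phi\preceq h$. Moreover $\phi\preceq h-1$ if $y\le r/2$.
\item[(ii)] $\phi\succeq h$ if $y\ge\max(1.01\beta r,\ |s|+\delta r)$.
\item[(iii)] $\phi\succeq h-1$ if $y\ge\max(r/20,\ |s|+\frac12r^{1/3+\varepsilon})$.
\end{itemize}
\end{lemma}

\begin{proof}
A path of diameter $\ell$ with $\phi\ge j$ is enclosed by a long $j$-contour, hence by $\gamma_j$. A path of diameter $\ell$ with $\phi<j$
inside $\gamma_j$ is enclosed by a long contour across which the surface steps down. Raising the interior
of such a contour by one respects the wall, so by the Peierls bound w.h.p.\ there is none.

By \eqref{eq:consts} and convexity, the limit region of level $j$, in lattice units, avoids the triangle
$\{y\le r_j\}$. It contains the part of the box outside the four triangles $\{y\le1.005\beta r_j\}$. Since
$r_{h+1}=(1+\eb)e^{4\beta}r$, Theorem~A(i) gives (i) and (ii). It also gives (iii) at macroscopic distance from the sides.

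Near the sides we use scaling: $h-1$ is the \emph{top} level of a smaller box. Let
$R=\lfloor e^{4\beta(h-1)+2\beta}\rfloor$. Then $H(R)=h-1$ and $\lambda(R)\to(1+\eb)e^{2\beta}>\lambda_c$, and the middle half of each side
of the limit shape is in the interior of its flat part. By Theorem~A, w.h.p.\ under $\mu_R$ we have $\phi\succeq h-1$ over the middle half of a side, at all distances
between $2R^{1/3+\varepsilon/2}$ and $R/4$ from it. This event is increasing, and on any sub-box of side $R$ the measure $\mu_L$ dominates
$\mu_R$. A bounded number of such sub-boxes, placed against the two sides, covers the remaining sites in (iii).
\end{proof}

\subsection{The recursion}
Let $M(s)=r\fm(s/r)$ for $|s|\le s_*$, and $M(s)=|s|$ otherwise. The \emph{curved maximum} $\xi(\sigma)$ is the least
$\xi\ge0$ such that $\phi\succeq h$ at all sites with
\[
|s|\le s_*+\sigma,\qquad M(s)+\ell\sqrt{(s_*-|s|)_+}+\xi\le y\le1.2\beta r .
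\]
By \eqref{eq:m} there is $c_0>0$ with
\begin{equation}\label{eq:quad}
r\fm(s/r)-|s|\ge c_0(|s|-s_*)^2/r,\qquad|s|\le1.2\beta r .
\end{equation}
Let $\mathcal A(\sigma)$ be the event that $\phi\succeq h$ at all sites with
\[
s_*+\sigma/2\le|s|\le s_*+3\sigma,\qquad|s|+c_0\sigma^2/r\le y\le1.2\beta r .
\]
Note that $\xi(3\sigma)\le c_0\sigma^2/r$ implies $\mathcal A(\sigma)$.

\begin{lemma}\label{lem:step}
Let $r^{2/3+\varepsilon}\le\sigma\le0.03\beta r$ and $d=r^\varepsilon\sqrt\sigma$. If $\mathcal A(\sigma)$ holds w.h.p., then
$\xi(\sigma)\le2d$ w.h.p.
\end{lemma}

\begin{proof}
Put $a=s_*+2\sigma$ and fix an integer $v$ with $|v|\le\sigma$. Let $\phi^+$ be the field of Proposition~\ref{prop:single}, translated to the
slab $|s-v|<a$, with its endpoints on the curve
\[
M_v(s)=r\fm\big((s-v)/r\big)+|v|+d .
\]
This is the arc, moved along one side of the box and then lifted by $d$. Let $g^+$ be the function $g$ of $\phi^+$. We work on the event of
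Proposition~\ref{prop:single}(a).

\emph{The single line avoids the lower stack.} Write $x=a-|s-v|$. By \eqref{eq:quad},
\begin{equation}\label{eq:avoid}
g^+(s)-|s|\ \ge\ d+c_0(x-2\sigma)^2/r-\ell\sqrt x-Cr^{0.3}\ \ge\ d/2 .
\end{equation}
Indeed, for $x\le4\sigma$ we have $\ell\sqrt x=o(d)$. For $x>4\sigma$ we have $\ell\sqrt x=o(x^2/r)$, because
$\sigma\ge r^{2/3+\varepsilon}$. Note that $d\ge r^{1/3+3\varepsilon/2}$. Also $r\le g^+\le1.15\beta r$, by \eqref{eq:m}.

\emph{Domination.} Apply Lemma~\ref{lem:SD} with $\phi^\hi=\phi$ and $\phi^\lo=\phi^+$ in
\begin{equation}\label{eq:Vplus}
V_+=\big\{|s-v|\le a-50\ell,\quad\max(r/10,\ |s|+r^{1/3+\varepsilon})\le y\le1.3\beta r\big\}.
\end{equation}
The levels on $\partial V_+$ are chosen as follows.
\begin{itemize}
\item On the top, and on the two lateral sides where $y\ge|s|+c_0\sigma^2/r$, take $j=h$. There $\phi\succeq h$ by
$\mathcal A(\sigma)$ and Lemma~\ref{lem:crude}(ii), while $\phi^+\preceq h$ by \eqref{eq:reflevels}.
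\item On the rest take $j=h-1$. There $\phi\succeq h-1$ by Lemma~\ref{lem:crude}(iii). These sites lie below
$g^+-\ell^3$ by \eqref{eq:avoid}, whose middle expression exceeds $d/2+c_0\sigma^2/r$ on the lateral sides. Hence $\phi^+\preceq h-1$.
\end{itemize}
So $\phi^+\le\phi$ on $V_+^\circ$, unless $\mathcal A(\sigma)$ or the event of Lemma~\ref{lem:crude} fails, up to an error $O(L^{-10})$.
By \eqref{eq:reflevels}, we then have $\phi\succeq h$ at all sites with
\begin{equation}\label{eq:concl}
|s-v|\le s_*,\qquad M_v(s)+\ell\sqrt{a-|s-v|}+Cr^{0.3}\le y\le1.2\beta r .
\end{equation}

The two events just named do not depend on $v$. Therefore \eqref{eq:concl} holds w.h.p.\ for all $|v|\le\sigma$ at once.
For $|s|\le s_*$ use $v=0$. For $s_*<|s|\le s_*+\sigma$ use $v=s-s_*\,\mathrm{sign}(s)$, for which $M_v(s)=|s|+d$.
Since $\ell\sqrt{2\sigma}+Cr^{0.3}\le d$, we obtain $\xi(\sigma)\le2d$.
\end{proof}

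Now define
\[
\sigma_0=0.03\beta r,\qquad\sigma_{n+1}=r^{1/2+\varepsilon}\sigma_n^{1/4}.
\]
The event $\mathcal A(\sigma_0)$ holds w.h.p.\ by Lemma~\ref{lem:crude}(ii), since $s_*+\sigma_0/2\ge1.01\beta r$.
We have $\sigma_n\asymp r^{b_n}$, where $b_0=1$ and $b_{n+1}=\frac12+\varepsilon+\frac14b_n$. These exponents decrease strictly to $\frac23+\frac43\varepsilon$.
For fixed $n$ and large $L$,
\[
3\sigma_{n+1}\le\sigma_n,\qquad2r^\varepsilon\sqrt{\sigma_n}\le c_0\sigma_{n+1}^2/r .
\]
So Lemma~\ref{lem:step} carries $\mathcal A(\sigma_n)$ to $\mathcal A(\sigma_{n+1})$. After finitely many steps,
\begin{equation}\label{eq:fixed}
\mathcal A(\sigma)\text{ holds w.h.p.\ for some deterministic }\sigma\in[r^{2/3+\varepsilon},r^{2/3+2\varepsilon}].
\end{equation}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:env}}
Take $\sigma$ as in \eqref{eq:fixed}, and let $\phi^+$ be the field from the proof of Lemma~\ref{lem:step} with $v=0$. Its lift is
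$d\le r^{1/3+2\varepsilon}$, and it can be coupled with $\phi$ so that w.h.p.\ $\phi^+\le\phi$ on $V_+^\circ$.

For the opposite bound, let $\phi^-$ be the field of Proposition~\ref{prop:single} with $a=s_*+100\ell$ and with endpoints on the curve
$r\fm(s/r)-r^{1/3}$. Let $g^-$ be its function $g$. Apply Lemma~\ref{lem:SD} with $\phi^\hi=\phi^-$ and $\phi^\lo=\phi$ in
\[
V_-=\{|s|\le s_*+50\ell,\quad r/10\le y\le1.3\beta r\}.
\]
Only the boundary sites inside the box matter. On the bottom take $j=h-1$, and elsewhere take $j=h$. The conditions on $\phi$ are
Lemma~\ref{lem:crude}(i). Those on $\phi^-$ follow from \eqref{eq:reflevels}, because $g^-(s)\le|s|-\frac12r^{1/3}$ on the lateral sides.
So w.h.p.\ $\phi\le\phi^-$ on $V_-^\circ$. Glue the two couplings along $\phi$.

We claim that w.h.p.\ every vertex $(s,y)$ of $\gamma_h$ with $|s|\le s_*$ and $y\le1.2\beta r$ satisfies
\begin{equation}\label{eq:trap}
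g^-(s)-\ell^3\le y\le g^+(s)+\ell^3 .
\end{equation}
By Theorem~A, such a vertex has $y\ge r/2$. Next to it start two $*$-connected paths of diameter $2\ell$, one with $\phi\ge h$
and one with $\phi\le h-1$. On the first we have $\phi^-\ge h$. By Proposition~\ref{prop:single}(a) this path cannot lie
on the side where $\phi^-$ has plateau value $h-1$, which proves the lower bound. If $y\le|s|+2r^{1/3+\varepsilon}$, the upper bound follows from
\eqref{eq:avoid}. Otherwise the second path lies in $V_+^\circ$, so $\phi^+\le h-1$ on it, and the same reasoning applies.

Theorem~\ref{thm:env} follows from \eqref{eq:trap} and the first item of Proposition~\ref{prop:single}(a), since $\varepsilon$ is arbitrary.

Both lifts are $o(\sqrt r)$, and both slabs have $a/r\to t_*$. By Proposition~\ref{prop:single}(b), the two processes
$r^{-1/2}(g^\pm(rt)-r\fm(t))$ have the same limit law. The contour crosses every diagonal $|s|\le s_*$, so
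\eqref{eq:trap} gives $g^-\le g^++2\ell^3$. In any subsequential joint limit the two processes are thus ordered and equal in law, hence equal.
So $\sup_{|s|\le s_*}|g^+-g^-|=o(\sqrt r)$ in probability, and \eqref{eq:trap} yields \eqref{eq:main}.

Finally, the regions $V_\pm$ which belong to different corners or different levels are at macroscopic distance from each other. For
corners this follows from $\beta r\le0.26L$, and for levels from $1.3\beta r_{h-1}<r_h/20$. We may therefore use the last sentence of
Lemma~\ref{lem:SD}, with independent slab fields in the different regions. This gives joint convergence with independent limits.\qed

\appendix

\section{The law of the single line}\label{app:law}
We prove Lemma~\ref{lem:law} by a Pirogov--Sinai expansion with truncated weights \cite{Z}; see \cite{DM} for such expansions in the SOS model.
The point is that the slab is too narrow for a new plateau to nucleate. This makes the area term exact over regions of area of order $L^2$.

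\subsection{Islands}
An \emph{island} $W$ is the gradient of a finitely supported function $\phi_W:\mathbb Z^2\to\mathbb Z$, such that the dual edges with
non-zero gradient form a non-empty connected set. Let $|W|$ be the sum of the moduli of the gradients. At most $C^n$ islands with $|W|=n$ contain a given
vertex, with $C$ absolute. The \emph{holes} of $W$ are the bounded components of its complement, and their union is its \emph{hull}.

Let $U$ be a finite set with $*$-connected complement. Configurations on $U$ with constant boundary height $j$ correspond bijectively to families of
vertex-disjoint islands with $\phi_W$ supported in $U$, through $\phi=j+\sum\phi_W$. The weight is $\prod e^{-\beta|W|}$.

Let $P_U$ be the measure with boundary height zero and no wall. Then
\begin{equation}\label{eq:pit}
P_U(\phi(x)\le-n)\le(1+\eb)e^{-4\beta n}.
\end{equation}
To see this, let $A_i$, $i\le n$, be the component of $x$ in $\{\phi\le-i\}$, together with the finite $*$-components of its complement.
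Adding $\sum\mathbf 1_{A_i}$ to $\phi$ lowers the energy by the sum of the perimeters $p(A_i)$. Summing over nested sequences gives the bound
$e^{-4\beta n}\prod_{A\ne\{x\}}(1-e^{-\beta(p(A)-4)})^{-1}$, which is \eqref{eq:pit}.

For a hole $D$ of $W$, let $Z^j_D$ be the partition function of the islands inside $D$ which do not touch $W$, with base height $j$ and with the wall.
It equals the partition function without the wall times $P_{D'}(\phi\ge-j)$, where $D'$ is the set of sites of $D$ not incident to a vertex of $W$. It vanishes for $j<0$. Put
\[
w_j(W)=e^{-\beta|W|}\prod_{D}Z_D^{\,j+\phi_W(D)}\big/Z_D^{\,j},\qquad j\in\{h-1,h\}.
\]
Sum over the external islands and iterate inside their holes. This shows that the partition function with the wall and with boundary height $j$
is that of a gas of vertex-disjoint islands with weights $w_j$. The external islands have the same law in both descriptions.

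Reset $w_j(W)=0$ if the $s$-extent of $W$ exceeds $2.4\beta e^{4\beta h}$. Any other island has $y$-extent at most $|W|/2$, and
sites with equal $y$ are spaced by $2$ in $s$. So its hull has at most $0.61\beta e^{4\beta h}|W|$ sites. By FKG and \eqref{eq:pit}, each ratio
in $w_j$ is at most $1/P_{D'}(\phi\ge-j)\le\exp((1+\eb)e^{-4\beta h}|D|)$. Hence, in every region where the truncation is not felt,
\begin{equation}\label{eq:ext}
\mathbb P(W\text{ is an external island})\le w_j(W)\le e^{-\beta|W|/3}.
\end{equation}
A $*$-connected set on which $\phi\ne j$ lies in the hull of a single external island, because distinct islands share no vertex.

Let $w_\infty(W)=e^{-\beta|W|}$. No hole of $W$ is deeper than $|W|/4$. For $|W|\le100h$, \eqref{eq:pit} therefore gives
$|w_j/w_\infty-1|\le Ch^2\min(1,e^{\beta|W|-4\beta h})$. Bound the minimum by $e^{\frac34(\beta|W|-4\beta h)}$, and use \eqref{eq:ext} for $|W|>100h$. For large $h$ this yields
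\begin{equation}\label{eq:wrate}
|w_j(W)-w_\infty(W)|\le e^{-2.8\beta h}\,e^{-\beta|W|/4}.
\end{equation}

\subsection{Free energies}
We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. Suppose that the weights are complex with
$|w(W)|\le2e^{-\beta|W|/4}$, and that $\beta$ is large. Then, for any finite collection of allowed islands, the logarithm of the partition function is an
absolutely convergent sum over clusters of allowed islands, analytic in the weights. Assign to a cluster the set $X$ of sites incident to its vertices. The clusters with a given $X$
have total modulus at most $e^{-2\kappa\beta|X|}$, with $\kappa>0$ absolute.

Let $\Phi_j(X)$ be the sum of the clusters with set $X$ for the weights $w_j$, and define
\[
f_j=\sum_{X\ni0}\frac{\Phi_j(X)}{|X|},\qquad\frac1{r_h}=f_h-f_{h-1}.
\]
To estimate $r_h$, let $U$ be a square of side $R=\lceil e^{4\beta h}\rceil$, where the truncation is not felt. Let $Z_U^j$ be its partition function with the wall. Then
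\[
\log\big(Z_U^h/Z_U^{h-1}\big)=R^2(f_h-f_{h-1})+\eb R .
\]
By FKG and \eqref{eq:pit}, the left side is at most $(1+\eb)e^{-4\beta h}R^2$.

For a lower bound, regard $Z_U^{h-1}$ as the sum over configurations with boundary height $h$ and $\phi\ge1$. Let $N$ be the
number of sites which are at height $h$ together with their four neighbours. By \eqref{eq:ext}, the mean of $N$ is $(1-\eb)R^2$. Lowering any
pairwise non-adjacent set of these sites to zero is an injective operation, and it costs $e^{-4\beta h}$ per site. The sum over such sets is at least
$\exp((1-\eb)e^{-4\beta h}N)$. Jensen's inequality now gives the matching lower bound. Hence $r_h=(1+\eb)e^{4\beta h}$, and in
particular the truncation is not felt in our slabs.

\subsection{Proof of Lemma~\ref{lem:law}}
First cut the slab off at a large distance in the $y$ direction. Prescribing $\gamma$ amounts to requiring $\phi\ge h$ at certain sites on its left and
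$\phi\le h-1$ at certain sites on its right. These sites are incident to vertices of $\gamma$, are determined by $\gamma$ locally, and include the two
sites next to each edge. Across an edge of $\gamma$,
\[
|\phi(x)-\phi(x')|=(\phi(x)-h)+1+(h-1-\phi(x')).
\]
So the weight of $\gamma$ is $e^{-\beta|\gamma|}$ times the partition functions of the two sides, with boundary heights $h$ and $h-1$ and with
these sign constraints.

At most one island of a given side passes through a given vertex of $\gamma$, and all its other islands vanish at the four sites around that vertex.
The constraints therefore just forbid certain islands. They do not affect the islands inside holes with $\phi_W\ne0$. Consequently each side is a gas with weights
$w_h$ or $w_{h-1}$, restricted to the allowed islands, and \eqref{eq:ext} holds conditionally on $\gamma$. The complement of each side is $*$-connected and unbounded. Hence whether an island is
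allowed can be read off from the sites incident to its vertices.

Let $S(x)$ be the plateau value at $x$. Expand the logarithms of the two partition functions, and subtract
\[
\sum_{x\in\text{slab}}f_{S(x)}=\sum_X\ \sum_{x\in X\cap\,\text{slab}}\frac{\Phi_{S(x)}(X)}{|X|}.
\]
Consider the term of a set $X$ in this difference.
\begin{itemize}
\item If $X$ lies in the slab and does not touch $\gamma$, the term is zero.
\item If $X$ leaves the slab and does not touch $\gamma$, then $S$ is determined on $X$ by the boundary conditions. The term has a default value which does not depend on $\gamma$.
\item If $X$ touches $\gamma$, let $\Psi(X,\gamma)$ be the term minus its default value. The latter is zero for $X$ inside the slab. Otherwise it is computed by reading $S$ off the boundary conditions by a fixed
translation covariant rule.
\end{itemize}
The sum of all default values is a constant. The bound, the locality and the symmetry of $\Psi$ follow from the construction. Define $\Psi_\infty$ in the same way from
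$w_\infty$. The estimate on $\Psi_h-\Psi_\infty$ follows from \eqref{eq:wrate} and Cauchy's estimate for the weights $w_\infty+z(w_j-w_\infty)$, $|z|\le e^{2.8\beta h}$.

Up to a constant, the number of sites with $S=h-1$ is $\frac12\int_\gamma y\,ds$, which in turn is a constant minus $\frac12\int_\gamma s\,dy$. Thus
$\sum_xf_{S(x)}=\text{const}+\sum_{\rm steps}\bar s\,\Delta y/2r$, and we obtain \eqref{eq:law}.

Finally, the bound on $\Psi$ is uniform in the cut-off. A path with $b$ backward steps has $2a+b$ forward steps. The step bounds at the start of the proof of Lemma~\ref{lem:pieces}
then show that $|\gamma|$ has exponential tails, uniformly in the cut-off for fixed $a$. So the cut-off can be removed, and this defines $\nu_{a,y_0}$.\qed

\section{Proof of the stochastic domination lemma}\label{app:SD}
The argument is a one-sided form of disagreement percolation \cite{vdBM}. Sample $\phi^\hi$ and $\phi^\lo$ independently, and call a site \emph{bad} if
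$\phi^\lo>\phi^\hi$ there. Reveal both fields outside $V$, and keep revealing the neighbours of revealed bad sites.

Say that the exploration succeeds if it reveals no site of $V^\circ$. In that case the two fields are ordered on the boundary of the unrevealed set. By the Markov property and the
monotonicity of the SOS model, we can resample them on that set so that $\phi^\lo\le\phi^\hi$. Frozen zeros of $\phi^\lo$ are consistent with this order. If the exploration fails, we change nothing.

Failure requires a bad path of diameter $\ell$ which starts at some $x\in\partial V$ and stays in $B(x,2\ell)$. Such an $x$ is not frozen. Fix $x$ and write $j=j(x)$.
It suffices to bound by $Ce^{-\ell}$ the probability that this path exists while $\phi^\hi\succeq j$ and $\phi^\lo\preceq j$ at $x$.

Explore $\phi^\hi$ from outside $B(x,9\ell)$, following the sites with $\phi^\hi<j$. If $\phi^\hi\succeq j$ at $x$, the unexplored set $U$ contains $B(x,7\ell)$, has
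connected complement, and has boundary heights at least $j$. On $U$, the field $\phi^\hi-j$ then dominates $P_U$.

In the same way, $\phi^\lo$ is dominated on a set $U'$, which contains all its non-frozen sites in $B(x,7\ell)$, by the field with boundary height $j$ and with the wall. By \eqref{eq:pit}, the
wall constraint has probability at least $\frac12$ there. It can thus be dropped at the cost of a factor $2$.

Each bad site has $\phi^\hi<j$ or $\phi^\lo>j$. So it remains to bound the probability that a path of diameter $\ell$ from $x$ is covered by the hulls of the islands of two independent
fields with laws $P_U$ and $P_{U'}$. Among the hulls which meet the path, keep those that are maximal under inclusion. Their islands form a connected set of
total size $n\ge\ell$, within distance $n$ of $x$. There are at most $C^n$ such collections, with $C$ absolute. Each is present with probability at most $e^{-\beta n}$, as one sees by removing it.
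Summing over $n$ and $x$ proves the lemma. For several regions, run the same exploration from the complement of their union.\qed

\end{document}
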